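\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\RM}{RM}

\title{Universality for random interpolation matrices on the Boolean cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the matrix that evaluates the $K=\binom{n}{\le d}$ multilinear monomials of degree at most $d$ at random points of $\{0,1\}^n$. For $2\le d\le\gamma n$, where $\gamma$ is a small absolute constant, we prove that its rank over $\F_2$ evolves like that of a uniformly random matrix, up to an exponentially small error, and that its $2$-adic cokernel obeys the Cohen--Lenstra law. Earlier work located the rank transition up to a relative error $o(1)$. It follows that exactly $K$ random points admit unique real interpolation with high probability, and that Reed--Muller codes of these degrees and their duals correct erasures as well as random linear codes do. We also show that the number of polynomial threshold functions of degree $d$ is $\binom{2^n}{K}2^{-O(n^2)}$, which sharpens and extends a theorem of Baldi--Vershynin. Our argument follows the exposure-and-coupling scheme used by Shen for cokernels of matrices with symmetries.
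\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The arithmetic of a large random matrix is remarkably insensitive to the law of its entries. Koml\'os \cite{Kom} proved that a square matrix of independent random bits is nonsingular with high probability. Maples \cite{Map} and Wood \cite{Woo} showed that each Sylow subgroup of its cokernel has the same limiting law as in the Haar model. Recently Shen \cite{She} obtained quantitative theorems of this kind for symmetric and alternating matrices. In all these models, the number of independent random variables is comparable to the number of entries. This paper treats a model in which $n$ random bits generate a column whose length may be exponential in $n$.

For $x\in\{0,1\}^n$, let
\[
\varphi(x):=\Bigl(\prod_{i\in S}x(i)\Bigr)_{S\subset[n],\ |S|\le d}\in\Z^K,\qquad K:=\binom{n}{\le d}=\sum_{i=0}^d\binom ni .
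\]
Let $x_1,x_2,\ldots,x_{2^n}$ be a uniformly random ordering of the cube. The \emph{interpolation matrix} $V_t$ is the $K\times t$ matrix with columns $\varphi(x_1),\ldots,\varphi(x_t)$. We write $V_t/2$ for its reduction modulo $2$. The basic question is how close $t$ can come to $K$, from either side, while the matrix keeps full rank. It has arisen in two different fields.

The first is coding theory. A word of the Reed--Muller code $\RM(n,d)$ can be recovered from its symbols at $x_1,\ldots,x_t$ exactly when $V_t/2$ has rank $K$. The dual code $\RM(n,n-d-1)$ corrects erasures at these positions exactly when $V_t/2$ has rank $t$. Abbe--Shpilka--Wigderson \cite{ASW} proved that $(1+o(1))K$ columns span when $d=o(n)$, and that $(1-o(1))K$ columns are independent when $d=o(\sqrt{n/\log n})$. Sberlo--Shpilka \cite{SS} extended the first statement to $d\le n/50$. Bhandari--Harsha--Saptharishi--Srinivasan \cite{BHSS} extended the second to $d\le\gamma n$ for a small constant $\gamma$. Codes of constant rate were treated by Kudekar et al.\ \cite{KKM}. None of these results describes the transition itself.

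The second is the study of threshold functions. Let $T(n,d)$ be the number of functions on the cube of the form $\operatorname{sgn}f$, where $f$ is a real polynomial of degree at most $d$ with no zero on the cube. Zuev \cite{Zue}, using work of Odlyzko \cite{Odl}, proved that $\log_2T(n,1)\sim n^2$, and Kahn--Koml\'os--Szemer\'edi \cite{KKS} found the second term. For higher degree, the problem is discussed by Saks \cite{Sak}. Baldi--Vershynin \cite{BV} proved that
\begin{equation}\label{eq:BV}
(1-C/\log n)^d\,nK\le\log_2T(n,d)\le nK\qquad(d\le n^{0.9}),
\end{equation}
which gives the leading term when $d=o(\log n)$. Their proof rests on the linear independence of random tensors; see also Vershynin \cite{Ver}. These independence results stop short of the square case $t=K$, which is the analogue of Koml\'os' theorem.

We resolve the transition for all degrees up to a small multiple of $n$. In the following theorems, $\gamma>0$ and $C$ are absolute constants. Let $U_t$ consist of the first $t$ columns of an infinite sequence of independent uniform vectors in $\F_2^K$.

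\begin{thm}\label{thm:field}
(Finite field case) Let $2\le d\le\gamma n$. The random sequences
\[
\bigl(\rank(V_t/2)\bigr)_{0\le t\le2^n}\qquad\text{and}\qquad\bigl(\rank U_t\bigr)_{0\le t\le2^n}
\]
are at total variation distance at most $C2^{-n/20}$. In particular, for $0\le u\le K$, each of the matrices $V_{K+u}/2$ and $V_{K-u}/2$ has full rank with probability
\[
\prod_{i>u}(1-2^{-i})+O(2^{-n/20}).
\]
\end{thm}

On an erasure channel, the erased positions are uniformly distributed once their number is known. Hence, for every erasure probability, the block error probabilities of $\RM(n,d)$ and of its dual are within $C2^{-n/20}$ of those for a uniformly random generator matrix and parity-check matrix, respectively, of the same shape.

For the next result, put $\Cok(V_t):=\Z^K/V_t\Z^t$, and let $\Z_2$ denote the $2$-adic integers.

\begin{thm}\label{thm:adic}
($2$-adic case) Fix an integer $u\ge0$ and a finite abelian $2$-group $G$. As $n\to\infty$, uniformly over $2\le d\le\gamma n$,
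\[
\PP\bigl(\Cok(V_{K+u})\otimes\Z_2\simeq G\bigr)\longrightarrow\frac{\prod_{i>u}(1-2^{-i})}{|G|^u\,|\Aut(G)|}.
\]
Moreover, $\PP(\det V_K=0)\to0$.
\end{thm}

Thus, with high probability, every real function on $K$ random points of the cube is interpolated by exactly one multilinear polynomial of degree at most $d$.

\begin{thm}\label{thm:ptf}
(Threshold functions) Let $2\le d\le\gamma n$. Then
\[
2^{-Cn^2}\binom{2^n}{K}\le T(n,d)\le\binom{2^n}{K}.
\]
In particular, $\log_2T(n,d)=K\log_2(e2^n/K)+O(n^2)$.
\end{thm}

The upper bound is classical. Theorem \ref{thm:ptf} extends the range in which the leading term is determined from $d=o(\log n)$ in \eqref{eq:BV} to $d\le\gamma n$. Its error term does not grow with $d$, while the main term has order $n^{d+1}$ for fixed $d$ and is exponential in $n$ for linear $d$. To our knowledge, the three theorems are new.

\subsection{A brief summary of our method}

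We follow the scheme of Shen \cite{She}, which builds on Maples \cite{Map} and Ferber--Jain--Sah--Sawhney \cite{FJSS}. One reveals the matrix step by step and isolates a non-sparsity property of the vectors that annihilate the revealed part. Under this property, a Fourier expansion shows that the next step is almost a step of the Haar chain, and the two processes can be coupled.

Here the annihilating vectors are polynomials that vanish at the revealed points. We show that, near time $K$, all nonzero polynomials of this kind have exponentially small bias over $\F_2$. The ingredients come from the theory of Reed--Muller weights. For small bias, we use the moment argument of Ben-Eliezer--Hod--Lovett \cite{BHL}. For large bias, we approximate a polynomial by its derivatives, as in Bogdanov--Viola \cite{BoV} and Kaufman--Lovett--Porat \cite{KLP}. Related weight estimates are central to \cite{ASW,SS,BHSS}. We prove the versions that we need, and Theorem \ref{thm:field} then follows by coupling.

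The other two theorems need further arguments. Our count of biased polynomials does not extend to $\Z/2^k\Z$ with $\gamma$ independent of $k$. We therefore run the exposure process backward: we reveal slightly more than $K$ points and delete a few at random. This writes each relevant polynomial as a long sum of conditionally independent terms, whose parities alone supply enough cancellation modulo $2^k$.

For Theorem \ref{thm:ptf}, the span of most sets of $K-O(n)$ columns must contain no further column at all. This requires probabilities below $2^{-n}$, which the Fourier estimate cannot reach. We obtain them from exchangeability and the absence of short linear relations. This step is akin to the use of minimum distance by Tillich--Z\'emor \cite{TZ} and in \cite{KKM}. The passage from such sets to threshold functions is due to Zuev \cite{Zue}.

\subsection{Further questions}

Our constant $\gamma$ is small and has not been optimized. We prove nothing for $\gamma n<d\le n/2$, and the weaker conclusion of \cite{SS} holds in a larger range than our argument reaches. It is natural to ask whether Theorem \ref{thm:field} holds for all $d\le(1/2-\epsilon)n$, with a different error term.

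We also do not treat odd primes. Over $\F_p$ with $p$ odd, differencing along a translation of the cube does not lower the degree, so Corollary \ref{cor:count} has no immediate analogue. Finally, Theorem \ref{thm:adic} comes without a rate, and the factor $2^{O(n^2)}$ in Theorem \ref{thm:ptf} is probably not needed at this size.

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:nonsparse} formulates the non-sparsity assumptions and shows that they hold with high probability. Theorems \ref{thm:field}, \ref{thm:adic} and \ref{thm:ptf} are proved in Sections \ref{sec:field}, \ref{sec:adic} and \ref{sec:ptf}, respectively.

\subsection{Notations}

\textbf{Parameters.} We always assume $2\le d\le\gamma n$ with $\gamma$ sufficiently small. Since $n\ge2/\gamma$, this makes $n$ as large as we wish. We put
\[
\theta:=d/n,\qquad K_e:=\binom{n}{\le e},\qquad K_*:=4^{-d}K.
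\]
Constants in $O(\cdot)$ are absolute and independent of $\gamma$. Terms $o(1)$ refer to $n\to\infty$ and are uniform in $d$.

\textbf{Polynomials.} Unless stated otherwise, a \emph{polynomial} is multilinear of degree at most $d$ and has coefficients in $\F_2$. We identify it with its coefficient vector, so that $f(x)=f\cdot\varphi(x)$. For $x$ uniform in the cube, we set
\[
\wt(f):=\PP(f(x)\ne0),\qquad\bias(f):=\E(-1)^{f(x)}=1-2\wt(f).
\]

\section{Preliminaries}\label{sec:prelim}

\subsection{Preparations from coding theory}

The first proposition records the minimum distances of $\RM(n,d)$ and of its dual; see \cite[Chapter 13]{MS}.

\begin{prop}\label{prop:distance}
Every nonzero polynomial has weight at least $2^{-d}$. For any set of fewer than $2^{d+1}$ points of the cube, the vectors $\varphi(x)$ are linearly independent modulo $2$.
\end{prop}

The next bound follows from the work of Wei \cite{Wei} and of Keevash--Sudakov \cite{KS}. It appears in this form in \cite{BHL}.

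\begin{prop}\label{prop:wei}
Let $A\subset\F_2^s$ have at least $2^k$ elements. The restrictions to $A$ of the polynomials of degree at most $e$ form a space of dimension at least $\binom{k}{\le e}$.
\end{prop}

We will use the following elementary estimates.

\begin{lemma}\label{lem:size}
We have:
\begin{enumerate}
\item $K_{d-1}\ge\theta K/2$, and $K_{d-k}\le(2\gamma)^kK$ for $0\le k\le d$.
\item $n^2/2\le K\le2^{n/40}$.
\item $K_*\ge n^2/64$, and $K_*/(n\log K)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\binom{n}{i-1}/\binom ni=i/(n-i+1)$, which is at most $2\gamma$ for $i\le d$ and at least $\theta$ for $i=d$. Part (2) follows from $K\ge K_2$ and the entropy bound for a Hamming ball.

For (3), note that $K\ge(n/d)^d$. The quantity $(n/4d)^d$ increases with $d$ in our range, so $K_*\ge(n/8)^2$. Also $K\ge16^d$, so $K_*\ge K^{1/2}$. Hence $K_*\ge(n^2/64)^{3/4}K^{1/8}$.
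\end{proof}

\subsection{Auxiliary tools}

The limiting law in the Haar model is due to Friedman--Washington \cite{FW} for $u=0$; see \cite{Woo} for general $u$.

\begin{prop}\label{prop:haar}
Fix $u\ge0$, and let $H_D$ be a Haar-distributed $D\times(D+u)$ matrix over $\Z_2$. As $D\to\infty$, the probability that $\Cok(H_D)\simeq G$ tends to the limit displayed in Theorem \ref{thm:adic}. These limits sum to $1$ over all finite abelian $2$-groups $G$.
\end{prop}

The upper bound below is Schl\"afli's; see Cover \cite{Cov}. The lower bound follows from Zaslavsky's formula \cite{Zas}; see also \cite{Zue,BV}.

\begin{prop}\label{prop:regions}
Let $v_1,\ldots,v_N\in\R^K$ be nonzero. The number of regions cut out by the hyperplanes $v_i^\perp$ is at most $2\sum_{i<K}\binom{N-1}{i}$. It is at least the number of distinct subspaces spanned by subsets of $\{v_1,\ldots,v_N\}$.
\end{prop}

\section{The non-sparse assumptions}\label{sec:nonsparse}

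We need two properties of the random points. One concerns relations among the columns, and the other concerns polynomials that annihilate most of them.

\begin{defi}\label{def:nonsparse}
Given $\delta>0$, we consider the following properties.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} No nonempty set of at most $\delta K$ columns of $V_K$ sums to zero modulo $2$.
\item\label{N2} Every nonzero polynomial that vanishes at $K-n$ or more of the points $x_1,\ldots,x_{K+n}$ satisfies $|\bias(f)|\le2^{-n/10}$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm:nonsparse}
There is an absolute constant $\delta\in(0,1/2)$, independent of $\gamma$, such that \ref{N1} and \ref{N2} both hold with probability $1-O(2^{-3n/2})$.
\end{thm}

Both halves rest on one estimate. For $1\le j\le n/4$, put $\kappa_j:=2^{-8\theta j}K/40$. Since $8\theta\le1/10$ and $8\theta j\le2d$,
\begin{equation}\label{eq:kappa}
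\kappa_j\ge2^{-j/10}K/40\qquad\text{and}\qquad\kappa_j\ge K_*/40.
\end{equation}

\begin{lemma}\label{lem:zerosum}
Let $y_1,\ldots,y_w$ be independent uniform points of the cube. For every integer $1\le j\le n/4$,
\[
\PP\Bigl(\sum_{i=1}^w\varphi(y_i)\equiv0\bmod2\Bigr)\le2^{-(j-1)w}+2^{-\kappa_j}.
\]
\end{lemma}

\begin{proof}
Let $\psi(y)$ be the vector over $\F_2$ of the monomials of degree at most $d-1$ in the first $n-j$ coordinates of $y$. Let $\rho_i$ be the rank of $\psi(y_1),\ldots,\psi(y_i)$.

If the sum in the lemma vanishes, then $\sum_iy_i(l)\psi(y_i)=0$ for each of the last $j$ coordinates $l$. Given the first $n-j$ coordinates of all the points, these $j$ events are independent, and each has probability $2^{-\rho_w}$. So the probability in question is at most $\E\,2^{-j\rho_w}$.

Put $R:=\binom{n-2j}{\le d-1}$. By Proposition \ref{prop:wei}, a subspace of dimension less than $R$ contains $\psi(y)$ for fewer than $2^{n-2j}$ of the $2^{n-j}$ choices of the first $n-j$ coordinates. Thus, as long as $\rho_{i-1}<R$, the next point fails to raise the rank with conditional probability at most $2^{-j}$. This gives
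\[
\E\bigl(2^{-j\rho_i}\mathbf 1_{\rho_i<R}\bigr)\le(2^{-j}+2^{-j})\,\E\bigl(2^{-j\rho_{i-1}}\mathbf 1_{\rho_{i-1}<R}\bigr),
\]
and therefore
\begin{equation}\label{eq:rankbound}
\E\,2^{-j\rho_w}\le2^{-(j-1)w}+2^{-jR}.
\end{equation}

For $s\ge n/2$ and $i\le d$, we have $\binom{s-1}{i}/\binom si=1-i/s\ge1-2\theta\ge2^{-4\theta}$. Applying this $2j$ times and using Lemma \ref{lem:size}, we get
\[
jR\ge j\,2^{-8\theta j}K_{d-1}\ge\frac{\theta j}{2}\,2^{-8\theta j}K.
\]
If $\theta j\ge1/4$, this is at least $\kappa_j$, and we are done. Otherwise, we use \eqref{eq:rankbound} with $j':=\lceil1/(4\theta)\rceil$ in place of $j$. We have $j\le j'\le n/4$. The first term only decreases, and the exponent in the second is at least $2^{-2-8\theta}K/8\ge K/40\ge\kappa_j$.
\end{proof}

\subsection{Short relations}

\begin{proof}[Proof of Theorem \ref{thm:nonsparse}, property \ref{N1}]
Up to $K$ independent uniform points are distinct with probability at least $1-K^22^{-n}\ge1/2$. So the bound of Lemma \ref{lem:zerosum}, multiplied by $2$, applies to any $w$ specified columns of $V_K$. By Proposition \ref{prop:distance}, only $w\ge8$ needs to be considered. We take a union bound over the $\binom Kw$ sets of columns.

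\noindent{\bf Case 1. $8\le w\le n$.} Take $j=\lfloor n/4\rfloor$. By Lemma \ref{lem:size} and \eqref{eq:kappa},
\[
\binom Kw\bigl(2^{-(j-1)w}+2^{-\kappa_j}\bigr)\le2^{-nw/5}+K^n2^{-K_*/40}.
\]
Since $K_*/(n\log K)$ is large, the sum over these $w$ is $O(2^{-8n/5})$.

\noindent{\bf Case 2. $n<w\le\delta K$.} Put $L:=\log_2(eK/w)$, so that $\binom Kw\le2^{Lw}$. Take $j=\lceil L\rceil+3$, which is at most $n/4$. Then $j-1\ge L+2$, and \eqref{eq:kappa} gives
\[
\kappa_j\ge\frac{2^{-(L+4)/10}\,2^L}{40e}\,w\ge(L+2)w
\]
as soon as $L$ exceeds an absolute constant. We choose $\delta$ to ensure this. Each $w$ then contributes $O(2^{-2w})$, and the sum over $w>n$ is $O(2^{-2n})$.
\end{proof}

\subsection{Biased polynomials}

Let $W_\ell$ be the number of polynomials of weight at most $2^{-\ell}$. By Proposition \ref{prop:distance}, $W_\ell=1$ for $\ell>d$.

\begin{lemma}\label{lem:approx}
Let $\mathcal F$ be a set of polynomials, let $0<\beta\le1$, and let $k\le d$. Suppose that for every $f\in\mathcal F$ there is a random polynomial $g$ of degree at most $d-k$ such that $\PP(g(x)\ne f(x))\le(1-\beta)/2$ for every fixed $x$. Then, for all $\ell\ge1$,
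\[
\log_2|\mathcal F|\le\lceil2(\ell+1)/\beta^2\rceil K_{d-k}+\log_2W_\ell.
\]
\end{lemma}

\begin{proof}
Take $s=\lceil2(\ell+1)/\beta^2\rceil$ independent copies of $g$. By Hoeffding's inequality, their majority differs from $f$ at a given point with probability at most $\exp(-s\beta^2/2)\le2^{-\ell-1}$. So we can assign to $f$ a tuple of $s$ polynomials of degree at most $d-k$ whose majority differs from $f$ on at most a $2^{-\ell-1}$ fraction of the cube.

There are $2^{sK_{d-k}}$ tuples. If two members of $\mathcal F$ are assigned the same tuple, their difference has weight at most $2^{-\ell}$. Hence each tuple is used at most $W_\ell$ times.
\end{proof}

\begin{cor}\label{cor:count}
For $\ell\ge3$, we have $\log_2W_\ell=O(\gamma2^{-\ell}K)$. For $0<\beta\le1$, the number of polynomials with $|\bias(f)|\ge\beta$ is at most $2\cdot2^{O(\gamma K/\beta^2)}$.
\end{cor}

\begin{proof}
Identify the cube with $\F_2^n$. For independent uniform $y_1,\ldots,y_k$, the iterated derivative
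\[
g(x):=\sum_{S\subset[k]}f\Bigl(x+\sum_{i\in S}y_i\Bigr)
\]
has degree at most $d-k$. Each term with $S\ne\emptyset$ is evaluated at a uniform point, so $\PP(g(x)\ne f(x))\le(2^k-1)\wt(f)$.

Suppose that $3\le\ell\le d$ and $\wt(f)\le2^{-\ell}$. With $k=\ell-2$, the last probability is at most $1/4$. Lemma \ref{lem:approx}, with $\beta=1/2$ and $\ell+1$ in place of $\ell$, yields
\[
\log_2W_\ell\le8(\ell+2)(2\gamma)^{\ell-2}K+\log_2W_{\ell+1}.
\]
Since $(2\gamma)^{i-2}\le2\gamma\cdot4^{3-i}$ for $i\ge3$, summation proves the first claim.

If $\bias(f)\ge\beta$, we take $k=1$ and apply Lemma \ref{lem:approx} with $\ell=3$. This bounds the number of such $f$ by $2^{O(\gamma K/\beta^2)}$. The map $f\mapsto f+1$ reverses the sign of the bias, which gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonsparse}, property \ref{N2}]
Fix a set of $K-n$ indices, and note that $K-n\ge K/2$. A given polynomial $f$ vanishes at the corresponding points with probability at most $(1-\wt(f))^{K-n}$. We sum this bound over the nonzero $f$ with $|\bias(f)|>2^{-n/10}$. Choose an absolute constant $i_0\ge1$ such that
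\begin{equation}\label{eq:i0}
2^{1-i}\le2^{-(2i+3)/10}/160\qquad\text{for all }i\ge i_0.
\end{equation}

\noindent{\bf Case 1. $\wt(f)\le1/8$.} We group these polynomials according to $2^{-\ell-1}<\wt(f)\le2^{-\ell}$, where $3\le\ell\le d$. By Corollary \ref{cor:count}, for small $\gamma$ their contribution is at most
\[
\sum_{\ell=3}^dW_\ell\exp(-2^{-\ell}K/4)\le\sum_{\ell=3}^d\exp(-2^{-\ell}K/8)\le n\exp(-K_*/8).
\]

\noindent{\bf Case 2. $\wt(f)>1/8$ and $|\bias(f)|\ge2^{-i_0}$.} By Corollary \ref{cor:count}, the contribution is at most
\[
2\cdot2^{O(\gamma4^{i_0}K)}(7/8)^{K/2},
\]
which is at most $\exp(-K/20)$ for small $\gamma$.

\noindent{\bf Case 3. $2^{-i-1}<|\bias(f)|\le2^{-i}$ for some $i_0\le i\le n/10$.} For a uniformly random polynomial $f$, orthogonality of characters gives
\[
\E_f\bias(f)^w=\PP\Bigl(\sum_{l=1}^w\varphi(y_l)\equiv0\bmod2\Bigr),
\]
with $y_1,\ldots,y_w$ as in Lemma \ref{lem:zerosum}. Put $j:=2i+3\le n/4$, and let $w$ be the largest even integer with $(2i+2)w\le\kappa_j$. By Markov's inequality and Lemma \ref{lem:zerosum}, the proportion of polynomials with $|\bias(f)|>2^{-i-1}$ is at most
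\[
2^{(i+1)w}\bigl(2^{-(2i+2)w}+2^{-\kappa_j}\bigr)\le2\cdot2^{-(i+1)w}\le2^{2i+3-\kappa_j/2}.
\]
Each polynomial in the present range has
\[
(1-\wt(f))^{K-n}\le2^{n-K}(1+2^{-i})^K\le2^{n-K+2^{1-i}K}.
\]
By \eqref{eq:kappa} and \eqref{eq:i0}, $2^{1-i}K\le\kappa_j/4$. There are $2^K$ polynomials in all, so this value of $i$ contributes at most $2^{2n-\kappa_j/4}\le2^{2n-K_*/160}$.

Since $K_*\ge n^2/64$, the three cases together contribute at most $\exp(-K_*/500)$. There are $\binom{K+n}{2n}\le(2K)^{2n}$ choices for the set of indices. By Lemma \ref{lem:size}(3), property \ref{N2} fails with probability at most $2^{-2n}$.
\end{proof}

\section{Proof of the finite field case}\label{sec:field}

Let $h_t$ be the proportion of points $x$ of the cube for which $\varphi(x)$ lies in the column span of $V_t$ modulo $2$. Clearly $h_t$ is nondecreasing in $t$. Let $q_t$ be the conditional probability, given $x_1,\ldots,x_t$, that $\varphi(x_{t+1})$ lies in this span. The $t$ revealed points are counted by $h_t$, so for $t\le2K$,
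\begin{equation}\label{eq:qh}
h_t-2^{1-n}t\le q_t\le h_t.
\end{equation}

Let $\mathcal E$ be the event that every nonzero polynomial vanishing at $x_1,\ldots,x_{K-n}$ has $|\bias(f)|\le2^{-n/10}$. It depends only on these points and is implied by \ref{N2}. Hence $\PP(\mathcal E^c)=O(2^{-3n/2})$. The following proposition compares our transition kernel with the uniform one.

\begin{prop}\label{prop:transition}
Suppose that $\mathcal E$ holds. Let $t\ge K-n$, and put $k:=K-\rank(V_t/2)$. Then
\[
|h_t-2^{-k}|\le2^{-n/10}.
\]
\end{prop}

\begin{proof}
The polynomials that vanish at $x_1,\ldots,x_t$ form a space $Z$ of dimension $k$. The vector $\varphi(x)$ lies in the column span exactly when every member of $Z$ vanishes at $x$. Thus
\[
h_t=\E_x\,2^{-k}\sum_{f\in Z}(-1)^{f(x)}=2^{-k}+2^{-k}\sum_{0\ne f\in Z}\bias(f),
\]
and $\mathcal E$ bounds each term of the last sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:field}]
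We construct a coupling in two steps.

\noindent{\bf Step 1. Times up to $K-n$.} At time $K-n$, we have $k\ge n$. On $\mathcal E$, Proposition \ref{prop:transition} therefore gives $h_t\le h_{K-n}\le2^{1-n/10}$ for all $t\le K-n$. By \eqref{eq:qh}, the columns of $V_{K-n}/2$ are dependent with probability at most
\[
\sum_{t<K-n}\E q_t\le K\bigl(2^{1-n/10}+\PP(\mathcal E^c)\bigr)=O(2^{-n/20}).
\]
The columns of $U_{K-n}$ are dependent with probability at most $2^{-n}$. Outside these events, the two rank sequences agree up to time $K-n$.

\noindent{\bf Step 2. Times after $K-n$.} When $U_t$ has rank $K-k$, its next column leaves the rank unchanged with probability $2^{-k}$. On $\mathcal E$, Proposition \ref{prop:transition} and \eqref{eq:qh} show that the corresponding probability for $V_t/2$ is $2^{-k}+O(2^{-n/10})$, whatever the past, for $K-n\le t<K+n$. So we can couple these $2n$ steps with a total failure probability of $O(n2^{-n/10})$. The matrix $U_{K+n}$ has rank $K$ with probability at least $1-2^{-n}$, and from then on both sequences are constant.

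This proves the total variation bound. The matrices $U_{K+u}$ and $U_{K-u}$ have full rank with probabilities $\prod_{i=u+1}^{K+u}(1-2^{-i})$ and $\prod_{i=u+1}^K(1-2^{-i})$. Both are within $2^{-K}$ of the infinite product in the theorem.
\end{proof}

\section{Proof of the \texorpdfstring{$2$}{2}-adic case}\label{sec:adic}

Write $\mathbf e(z):=\exp(2\pi\sqrt{-1}z)$. In this section we also use polynomials with coefficients in $\Z/a\Z$, where $a$ is a power of $2$. The Fourier estimate that we need is the following.

\begin{prop}\label{prop:fourier}
Fix $k,D\ge1$, and put $a=2^k$. Let $\Phi$ be the maximum of $|\E_x\mathbf e(f(x)/a)|$ over all $f\in(\Z/a\Z)^K$ that vanish at $x_1,\ldots,x_{K-D}$ and are nonzero modulo $2$. For every $\eta>0$,
\[
\PP\bigl(\rank(V_{K-D}/2)=K-D\text{ and }\Phi>\eta\bigr)=o(1).
\]
\end{prop}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{thm:adic}, assuming Proposition \ref{prop:fourier}]
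Choose $a=2^k$ larger than the exponent of $G$. A finitely generated $\Z_2$-module $H$ is isomorphic to $G$ if and only if $H/aH$ is. So it is enough to study cokernels modulo $a$.

Fix $D$. By Theorem \ref{thm:field}, the columns of $V_{K-D}/2$ are independent with probability at least $1-2^{-D}-o(1)$. On this event,
\[
\Cok(V_{K-D})\otimes\Z/a\Z\simeq(\Z/a\Z)^D.
\]
A nontrivial character of this group sends the class of $\varphi(x)$ to $\mathbf e(f(x)/2^{k'})$ for some $1\le k'\le k$. Here $f\in(\Z/2^{k'}\Z)^K$ vanishes at $x_1,\ldots,x_{K-D}$ and is nonzero modulo $2$. Apply Proposition \ref{prop:fourier} for each $k'$. By Fourier inversion, outside a further event of probability $o(1)$, the class of $\varphi(x)$ for a uniform point $x$ is within $o(1)$ of uniform in total variation.

Given the past, the next $D+u$ points are within $o(1)$ of being independent and uniform. Therefore the law of $\Cok(V_{K+u})\otimes\Z/a\Z$ is within $2^{-D}+o(1)$ of the law of the cokernel of a uniform $D\times(D+u)$ matrix over $\Z/a\Z$. Let $n\to\infty$ and then $D\to\infty$. Proposition \ref{prop:haar} gives the first assertion.

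The limits sum to $1$, so $\Cok(V_K)\otimes\Z_2$ is finite with probability tending to $1$. This means that $\det V_K\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
Fix an integer $s\ge1$, which will tend to infinity after $n$. Put $M:=K+s$ and $m:=s+D$. The terms $o(1)$ below may depend on $a$, $D$ and $s$.

\noindent{\bf Step 1. Reversing the exposure process.} Let $I=(i_1,\ldots,i_m)$ be a uniformly random sequence of distinct elements of $[M]$, independent of the points. By exchangeability, we may replace $x_1,\ldots,x_{K-D}$ by the points $x_i$ with $i\in[M]\setminus I$.

Let $\mathcal G$ be the event that $V_M/2$ has rank $K$ and that every nonzero polynomial over $\F_2$ vanishing at $K-n$ or more of $x_1,\ldots,x_M$ has $|\bias(f)|\le2^{-n/10}$. By Theorems \ref{thm:field} and \ref{thm:nonsparse}, $\PP(\mathcal G)\ge1-2^{-s}-o(1)$.

On $\mathcal G$, we make the following choices, which do not depend on $I$. Choose $B\subset[M]$ indexing $K$ columns that form a basis modulo $2$, and hence modulo $a$. For $i\in B$, let $f_i\in(\Z/a\Z)^K$ take the value $1$ at $x_i$ and the value $0$ at all other $x_j$ with $j\in B$. For $i\notin B$, put $f_i=0$. Then every $f\in(\Z/a\Z)^K$ satisfies
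\[
f=\sum_{i\in[M]}f(x_i)f_i.
\]
The kernel of $V_M$ modulo $a$ is free of rank $s$. Choose a basis of it, and let $\lambda_i\in(\Z/a\Z)^s$ list the $i$th coordinates of the basis vectors. We call $\lambda_i$ the \emph{label} of $i$.

A vector $\alpha\in(\Z/a\Z)^M$ lists the values of a polynomial at $x_1,\ldots,x_M$ if and only if $\sum_i\alpha_i\lambda_i=0$. So the polynomials that vanish at the points indexed by $[M]\setminus I$ are exactly
\begin{equation}\label{eq:param}
f^\alpha:=\sum_{l=1}^m\alpha_lf_{i_l},\qquad\text{where }\alpha\in(\Z/a\Z)^m\text{ and }\sum_{l=1}^m\alpha_l\lambda_{i_l}=0.
\end{equation}
We have $f^\alpha(x_{i_l})=\alpha_l$, and $f^\alpha$ is nonzero modulo $2$ exactly when $\alpha$ is. The columns outside $I$ are independent modulo $2$ exactly when $\lambda_{i_1},\ldots,\lambda_{i_m}$ span $\F_2^s$ modulo $2$. In that case, \eqref{eq:param} has $a^D$ solutions $\alpha$.

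Call the sequence of labels $(\lambda_{i_1},\ldots,\lambda_{i_m})$ \emph{regular} if it spans in this sense and every solution $\alpha$ that is nonzero modulo $2$ has at least $m/4$ odd entries. We claim that
\begin{equation}\label{eq:regular}
\PP(\mathcal G\text{ holds, and the labels span but are not regular})\le2^De^{-m/8}+o(1).
\end{equation}
To see this, reveal the $K-D$ points outside $I$ first. If their columns are independent modulo $2$, then $2^D-1$ nonzero polynomials over $\F_2$ vanish on them. By Theorem \ref{thm:nonsparse}, with probability $1-o(1)$ these all have bias $o(1)$. By Hoeffding's inequality, each of them then equals $1$ at fewer than $m/4$ of the remaining $m$ points with probability at most $e^{-m/8}+o(1)$. This proves \eqref{eq:regular}.

\noindent{\bf Step 2. The labels do not determine the parities.} From now on, fix $x_1,\ldots,x_M$ satisfying $\mathcal G$. Let $x,x'$ be independent uniform points of the cube. Put
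\[
v_i:=f_i(x)-f_i(x'),\qquad S(A):=\frac1M\sum_{i\in A}(-1)^{v_i}\quad(A\subset[M]).
\]
For distinct $i,j\in B$, the polynomial $f_i+f_j$ is nonzero modulo $2$ and vanishes at $K-2$ of the fixed points. Its reduction therefore has bias at most $2^{-n/10}$ in absolute value. Hence, for every $A$,
\[
\E\,S(A)^2=\frac1{M^2}\sum_{i,j\in A}\bias(f_i+f_j\bmod2)^2\le2^{-n/5}+\frac{2s+1}{M}=o(1).
\]

The labels divide $[M]$ into at most $a^s$ classes. Call a class $A$ \emph{mixed} if each parity of $v_i$ occurs for at least a quarter of the indices $i\in A$. A class that is not mixed has $|A|/M\le2|S(A)|$. So the expected proportion of indices that lie in such classes is $o(1)$.

Suppose that $A$ is mixed, $i$ is uniform in $A$, and $b$ is odd. Two independent copies of $v_i$ have different parities with probability at least $3/8$. Therefore
\begin{equation}\label{eq:contract}
\bigl|\E_i\,\mathbf e(bv_i/a)\bigr|\le\varrho:=\Bigl(1-\tfrac38\bigl(1-\cos(2\pi/a)\bigr)\Bigr)^{1/2}<1.
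\end{equation}

\noindent{\bf Step 3. The second moment.} At a cost of $m^2/M=o(1)$ in total variation, we may take $i_1,\ldots,i_m$ independent and uniform in $[M]$. We continue to define $f^\alpha$ by \eqref{eq:param}.

Condition on the sequence of labels $\Lambda:=(\lambda_{i_1},\ldots,\lambda_{i_m})$. This fixes the set of solutions $\alpha$. It leaves the indices independent, each uniform in its class. Hence, for every solution $\alpha$,
\[
\E_I\Bigl(\bigl|\E_x\mathbf e(f^\alpha(x)/a)\bigr|^2\Bigm|\Lambda\Bigr)
=\E_{x,x'}\prod_{l=1}^m\E_I\bigl(\mathbf e(\alpha_lv_{i_l}/a)\mid\lambda_{i_l}\bigr).
\]
Suppose that $\Lambda$ is regular and that $\alpha$ is nonzero modulo $2$. If all $m$ classes are mixed, then \eqref{eq:contract} bounds the product by $\varrho^{m/4}$ in absolute value. By Step 2, all $m$ classes are mixed with probability $1-o(1)$ over $\Lambda$, $x$ and $x'$.

Summing over at most $a^D$ solutions and applying Markov's inequality, we obtain
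\[
\PP(\Lambda\text{ is regular and }\Phi>\eta)\le\eta^{-2}a^D\varrho^{m/4}+o(1).
\]
Together with Step 1, this bounds the probability in the proposition by
\[
2^{-s}+2^De^{-m/8}+\eta^{-2}a^D\varrho^{m/4}+o(1).
\]
Letting $n\to\infty$ and then $s\to\infty$ completes the proof.
\end{proof}

\section{Proof of the bound for threshold functions}\label{sec:ptf}

Let $\pi_t$ be the probability that the columns of $V_t/2$ are linearly dependent. Theorem \ref{thm:field} determines $\pi_t$ up to an error $O(2^{-n/20})$. We now need a bound that goes below $2^{-n}$.

\begin{thm}\label{thm:tail}
Let $\delta$ be as in Theorem \ref{thm:nonsparse}. For $0\le u\le K$,
\[
\pi_{K-u}=O\bigl((1-\delta/2)^u+2^{-3n/2}\bigr).
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:ptf}, assuming Theorem \ref{thm:tail}]
The number $T(n,d)$ counts the regions of $\R^K$ cut out by the hyperplanes $\varphi(x)^\perp$. For $i\le K$, we have $\binom{2^n}{i-1}\le\frac13\binom{2^n}{i}$. So Proposition \ref{prop:regions} gives
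\[
T(n,d)\le2\sum_{i<K}\binom{2^n}{i}\le\binom{2^n}{K}.
\]

For the lower bound, take $u=\lceil An\rceil$, where the absolute constant $A$ is large enough that $\pi_{K-u+1}=O(2^{-3n/2})$. Since $K\ge n^2/2$, we have $u<K$. Put $t:=K-u$. The expected number of points $x\notin\{x_1,\ldots,x_t\}$ for which
\[
\varphi(x_1),\ldots,\varphi(x_t),\varphi(x)
\]
are dependent modulo $2$ is $(2^n-t)\pi_{t+1}=O(2^{-n/2})$.

Integer vectors that are independent modulo $2$ are independent over $\R$. Hence, for at least half of the $t$-element subsets $Y$ of the cube, the real span of $\varphi(Y)$ contains no $\varphi(x)$ with $x\notin Y$. Distinct subsets with this property span distinct subspaces. By Proposition \ref{prop:regions},
\[
T(n,d)\ge\frac12\binom{2^n}{K-u}\ge2^{-nu-1}\binom{2^n}{K}.
\]
Finally, Stirling's formula and $K\le2^{n/40}$ give $\log_2\binom{2^n}{K}=K\log_2(e2^n/K)+O(n)$.
\end{proof}

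\begin{proof}[Proof of Theorem \ref{thm:tail}]
Choose an absolute constant $D$ with $2^{-D}\le\delta/8$, and let $t\le K-D$. Call a column of $V_{t+1}/2$ \emph{redundant} if it lies in the span of the other $t$ columns. Let $r$ be the probability that the last column is redundant. We estimate $r$ in two ways.

On the one hand, by exchangeability, $r$ is the expected proportion of redundant columns. Suppose that the columns are dependent and that \ref{N1} holds. Then some set of more than $\delta K\ge\delta(t+1)$ columns sums to zero, and all its members are redundant. So Theorem \ref{thm:nonsparse} gives
\[
r\ge\delta\pi_{t+1}-O(2^{-3n/2}).
\]

On the other hand, we can split according to whether the first $t$ columns are dependent. If they are independent, the last column is redundant exactly when the first dependency appears at time $t+1$. This part contributes $\pi_{t+1}-\pi_t$. For the other part, \eqref{eq:qh} and Proposition \ref{prop:transition} show that, on $\mathcal E$,
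\[
q_t\le h_t\le h_{K-D}\le2^{-D}+2^{-n/10}\le\delta/4.
\]
Consequently,
\[
r\le\pi_{t+1}-\pi_t+\frac\delta4\pi_t+O(2^{-3n/2}).
\]

Comparing the two estimates yields $(1-\delta/4)\pi_t\le(1-\delta)\pi_{t+1}+O(2^{-3n/2})$. Thus
\[
\pi_t\le(1-\delta/2)\pi_{t+1}+O(2^{-3n/2}).
\]
Iterating downward from $\pi_{K-D}\le1$ proves the theorem for $u\ge D$. For $u<D$, the bound is trivial.
\end{proof}

\appendix
\section{Index of notations}

\begin{center}
\begin{tabular}{ll}
\hline
Notation & Meaning\\
\hline
$K$, $K_e$ & Numbers of multilinear monomials of degree at most $d$, at most $e$\\
$\theta$, $K_*$, $\kappa_j$ & $d/n$, \ $4^{-d}K$, \ $2^{-8\theta j}K/40$\\
$\varphi(x)$ & Vector of the monomials of degree at most $d$ at $x$\\
$V_t$, $U_t$ & Interpolation matrix; uniform $K\times t$ matrix over $\F_2$\\
$T(n,d)$ & Number of polynomial threshold functions of degree at most $d$\\
$W_\ell$ & Number of polynomials of weight at most $2^{-\ell}$\\
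$h_t$ & Proportion of the cube whose column lies in the span of $V_t/2$\\
$q_t$ & Conditional probability that the next column lies in that span\\
$\pi_t$ & Probability that $V_t/2$ has dependent columns\\
\hline
\end{tabular}
\end{center}

\end{document}
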